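\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Kh}{\mathrm{Kh}}
\newcommand{\rKh}{\widetilde{\mathrm{Kh}}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}

\title[The Jones polynomial of knots of width two]{A supersingular elliptic curve and the Jones polynomial of knots of width two}
\author{Claude}
\date{Autonomous unpublished manuscript}

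\begin{document}

\begin{abstract}
We prove that the Jones polynomial detects the unknot among knots whose reduced mod 2 Khovanov homology occupies at most two diagonals, and that Shumakovitch's torsion conjecture holds for these knots. The proofs rest on a Lee-type deformation of Khovanov homology, an algebraic counterpart of Daemi's plane Floer homology built from the supersingular elliptic curve in characteristic two. An automorphism of the curve forces the resulting spectral sequence to preserve the quantum grading modulo six.
\end{abstract}

\maketitle

\section{Introduction}

The question of whether the Jones polynomial $V_K(t)$ \cite{Jon85} detects the unknot is as old as the polynomial itself. The analogous statement for unlinks is false \cite{EKT03}. For knots, the answer is positive within the adequate \cite{LT88} and semiadequate \cite{Sto11} classes, and it has been verified up to 24 crossings \cite{TS21}. The result closest to ours is due to Lowrance and Spyropoulos.

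\begin{theorem}[\cite{LS17}]
\label{thm:LS}
If a nontrivial knot $K$ is almost alternating or has Turaev genus one, then $V_K(t)\neq 1$.
\end{theorem}

Theorem \ref{thm:LS} is proved by computing extreme coefficients of the Kauffman bracket of a special diagram. Categorification suggests another route. The Jones polynomial is the graded Euler characteristic of Khovanov homology \cite{Kho00}, which detects the unknot by work of Kronheimer and Mrowka \cite{KM11}. The only obstacle is therefore cancellation in the Euler characteristic. There is none if the reduced homology lies on one diagonal. With two diagonals there can be a good deal: the torus knot $T(3,5)$ has seven generators, but its Jones polynomial is $t^4+t^6-t^{10}$.

In this paper we control the cancellation between two diagonals. We borrow the strategy from Spyropoulos, Vidyarthi, and Zhang \cite{SVZ26}. To compute the odd Khovanov invariants of 2-knots, they let an abelian Floer theory of the branched double cover, Daemi's plane Floer homology \cite{Dae15}, play the part of Lee's deformation \cite{Lee05}.

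We work over $\F=\Z/2\Z$ unless other coefficients are displayed, and we use the model of the reduced Khovanov complex from \cite[Section 4]{ORS13}. Let $D\subset S^2$ be a diagram of an oriented link $L$, with $n_+$ positive and $n_-$ negative crossings. For a complete resolution $R$ of $D$, let
\[
W(R):=\widetilde H_0(R;\F)
\]
be the space of sums of an even number of its circles. The complex assigns the exterior algebra $\Lambda^*W(R)$ to $R$. If $R'$ is obtained from $R$ by merging two circles $a$ and $b$, then $W(R')=W(R)/(a+b)$. The \emph{merge map} is the projection $\Lambda^*W(R)\to\Lambda^*W(R')$. The \emph{split map} goes in the opposite direction and is multiplication by $a+b$. The differential is the sum of these maps over the edges of the cube of resolutions. If $R$ has $r$ one-resolutions, then $\Lambda^iW(R)$ has gradings
\begin{equation}
\label{eq:gradings}
h=r-n_-,\qquad q=\dim W(R)-2i+r+n_+-2n_-.
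\end{equation}
The homology $\rKh(L)$ is the usual reduced Khovanov homology over $\F$. We set
\[
j:=q/2\qquad\text{and}\qquad\delta:=j-h.
\]
For a knot these are integers, and $V_K(t)=\sum(-1)^ht^j\dim\rKh{}^{h,2j}(K)$. Recall also that $\det(K)=|V_K(-1)|$ is the order of the first homology of the branched double cover $\Sigma(K)$.

A \emph{diagonal} is a level set of $\delta$. We write $w(L)$ for the number of diagonals on which $\rKh(L)$ is nonzero. For knots, the condition $w(K)\le2$ is the same as having homological width at most two; see Lemma \ref{lem:adjacent}.

\subsection{Statement of results}

\begin{theorem}
\label{thm:main}
If $K$ is a knot with $w(K)\le2$ and $V_K(t)=1$, then $K$ is the unknot.
\end{theorem}

The knots in Theorem \ref{thm:LS} satisfy $w(K)\le 2$ \cite{CKS07}, so Theorem \ref{thm:main} contains that result. It is in turn a special case of an inequality. Write $V_K(t)=\sum_ja_jt^j$ and put
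\[
\mu(K):=\sum_{3\nmid j}(-1)^j\,j\,a_j.
\]

\begin{theorem}
\label{thm:bound}
If $K$ is a knot with $w(K)\le2$ and $\det(K)=1$, then
\[
\dim\rKh(K)\le1+\tfrac43\,|\mu(K)|.
\]
If such a knot is nontrivial, then $\mu(K)\ne0$, and in particular $V_K(t)\neq V_K(t^{-1})$.
\end{theorem}

Thus two integers read off from the Jones polynomial, $\det$ and $\mu$, suffice to recognize the unknot in this class. For $T(3,5)$ we have $\mu=-6$, and the inequality reads $7\le9$. The width hypothesis in Theorem \ref{thm:bound} cannot be relaxed, since the connected sum of $T(3,5)$ with its mirror image has $w=3$, $\det=1$, and $\mu=0$.

The hypothesis can often be checked without computing any homology. If $L_0$ and $L_1$ are the two resolutions of $K$ at a crossing, the skein exact sequence gives $w(K)\le w(L_0)+w(L_1)$. Quasi-alternating links have $w=1$ \cite{MO08}, so we obtain the following.

\begin{corollary}
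Suppose that a nontrivial knot $K$ has a diagram with a crossing whose two resolutions are quasi-alternating. Then $V_K(t)\ne1$.
\end{corollary}

Our second application concerns Shumakovitch's conjecture \cite[Conjecture 1]{Shu14}, which predicts an element of order two in the unreduced integral Khovanov homology of every nontrivial knot. The known cases include alternating knots \cite{Shu14} and knots of unknotting number one \cite{GW23}.

\begin{theorem}
\label{thm:torsion}
If $K$ is a nontrivial knot with $w(K)\le2$, then $\Kh(K;\Z)$ contains an element of order two.
\end{theorem}

These results settle both questions in width two only, and we make no claim about either one for wider knots. The preprint \cite{CC26} announces that the Jones polynomial detects the unknot in general. We have not verified that claim and do not use it; it would not give Theorem \ref{thm:bound} or Theorem \ref{thm:torsion}.

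\subsection{Outline of proof}
\label{ss:outline}

The deformation used in \cite{SVZ26} has the following form in characteristic two.

\begin{theorem}[See \cite{Dae15}, Theorems 2--4]
\label{thm:daemi}
Over a Novikov field of characteristic two, there is a spectral sequence from the reduced Khovanov homology of the mirror of $L$ to the plane Floer homology of $\Sigma(L)$. Each differential changes $\delta$ by one. If $\det(L)\ne0$, the limit has dimension $\det(L)$.
\end{theorem}

If $V_K(t)=1$, then this limit is one-dimensional, like that of the reduced Lee spectral sequence. The resulting constraint is too weak for Theorem \ref{thm:main}, because short differentials are allowed; see the remark in Subsection \ref{ss:jones}. We therefore construct a version with an extra symmetry.

\begin{theorem}
\label{thm:ss}
Let $L$ be a link with $\det(L)\neq0$. There is a spectral sequence with $E_2=\rKh(L)$ such that
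\begin{enumerate}[label=(\roman*)]
\item $d_k$ lowers $\delta$ by $1$ and raises $j$ by $k-1$;
\item $d_k=0$ unless $k\equiv1\pmod3$;
\item $E_\infty$ has dimension $\det(L)$ and lies on a single diagonal.
\end{enumerate}
\end{theorem}

The essential new feature is (ii). To obtain it, let $C$ be the elliptic curve $y^2+y=x^3$ over $\F$. Over $\F_4$ it has an automorphism $\rho$ of order three, whose eigenvalues we record by a \emph{weight} in $\Z/3\Z$. To a connected diagram $D$ of $L$ without nugatory crossings, we associate a power $A$ of $C$ and a line bundle $\cL$ on $A$ modeled on the Goeritz form. The cohomology of $\cL$ takes the place of plane Floer homology.

\begin{proposition}
\label{prop:limit}
If $\det(L)\neq0$, then $H^*(A,\cL)$ has dimension $\det(L)$ and is concentrated in one degree.
\end{proposition}

\begin{proposition}
\label{prop:page}
The line bundle $\cL$ is homotopy equivalent to a $\rho$-equivariant filtered complex of vector bundles whose hypercohomology spectral sequence has the reduced Khovanov complex of $D$ as its first page $(E_1,d_1)$. Up to additive constants, the filtration degree is $h$, the total degree is $-\delta$, and the weight is $-j$ modulo $3$.
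\end{proposition}

Theorem \ref{thm:ss} follows from the two propositions. Since $\det(L)\ne0$, a diagram of $L$ with the fewest crossings is connected and has no nugatory crossing. The differential $d_k$ raises the filtration degree by $k$ and the total degree by $1$, which gives (i). It commutes with $\rho$, so it preserves $j$ modulo $3$, which gives (ii). Part (iii) is Proposition \ref{prop:limit}.

Now suppose that $w(K)=2$ and $\det(K)=1$. Every differential runs from the upper diagonal to the lower one and increases $j$. The cancelling pairs with $3\nmid j$ therefore all contribute to $\mu(K)$ with the same sign, which bounds their number. The remaining generators are bounded using the Bar-Natan spectral sequence, whose differentials on two diagonals always change $j$ modulo $3$.

\begin{remark}
The construction was suggested by mirror symmetry for elliptic curves \cite{PZ98}. The flat $U(1)$ connections on a boundary torus form a 2-torus, and the three fillings in a surgery triad determine three circles in it. The mirror objects are the sheaves $\cO(-o)$, $\cO$, and $\cO_o$, where $o$ is the origin of an elliptic curve. Novikov coefficients correspond to a Tate curve, but on the algebraic side any curve may be used. This is motivation only: we do not identify our spectral sequence with Daemi's, nor do we need its higher pages to be link invariants. Line bundles on powers of elliptic curves are also attached to linking matrices in \cite{GKMP25}, for a different purpose.
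\end{remark}

\subsection{Outline of paper}

Section \ref{s:bundle} introduces the line bundle and proves Proposition \ref{prop:limit}. In Section \ref{s:ss} we resolve it by a cube of complexes and prove Proposition \ref{prop:page}. Theorems \ref{thm:main}, \ref{thm:bound}, and \ref{thm:torsion} are deduced in Section \ref{s:width}, which uses the earlier sections only through Theorem \ref{thm:ss}.

\section{The Goeritz line bundle}
\label{s:bundle}

This section collects the facts we need about powers of $C$ and attaches a line bundle to a link diagram. Our reference for abelian varieties is \cite{Mum70}.

\subsection{Powers of the supersingular curve}

The origin $o$ of $C\colon y^2+y=x^3$ is the point at infinity. Let $\omega\in\F_4$ be a primitive cube root of unity, and set
\[
\rho(x,y)=(\omega x,y).
\]
This map fixes $o$, so it is a group automorphism. All of our varieties and sheaves are defined over $\F$, and statements involving $\rho$ refer to their extensions to $\F_4$. We regard $\cO$ and $\cO(\pm o)$ as subsheaves of the sheaf of rational functions. They are then $\rho$-equivariant, as are the inclusions between them.

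We say that a vector space has \emph{weight} $m\in\Z/3\Z$ if $\rho^*$ acts on it by $\omega^{-m}$. The function $x/y$ is a local parameter at $o$, so the cotangent line at $o$ has weight $-1$, and the tangent line $T=\cO(o)|_o$ has weight $1$. The connecting map of
\[
0\to\cO\to\cO(o)\to\cO(o)|_o\to0
\]
is an isomorphism $T\to H^1(C,\cO)$. Hence $H^1(C,\cO)$ has weight $1$ as well.

For a finitely generated free abelian group $\Gamma$, let $C_\Gamma=\Hom(\Gamma,C)$. This is a power of $C$ depending contravariantly on $\Gamma$. The automorphism $\rho$ acts on it diagonally and commutes with every map induced by a homomorphism of free abelian groups. Let $\cO_0$ be the skyscraper sheaf at the origin. Since a line over $\F$ has only one basis, there are natural identifications of algebras
\begin{equation}
\label{eq:exterior}
H^*(C_\Gamma,\cO)=\Lambda^*(\Gamma\otimes\F),\qquad
\Ext^*(\cO_0,\cO_0)=\Lambda^*(T_0C_\Gamma)=\Lambda^*\Hom(\Gamma,\F).
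\end{equation}
Both follow from the case $\Gamma=\Z$ by the K\"unneth formula. In the first, $\gamma\in\Gamma$ corresponds to the pullback of the nonzero class $\theta\in H^1(C,\cO)$ under evaluation at $\gamma$. This is additive in $\gamma$, because the group law pulls $\theta$ back to $\theta\otimes1+1\otimes\theta$. The space $H^p(C_\Gamma,\cO)$ has weight $p$.

\subsection{Tait graphs}
\label{ss:tait}

Fix a connected diagram $D$ of $L$ without nugatory crossings, together with a checkerboard coloring. The \emph{Tait graph} $G\subset S^2$ has a vertex in each black region and an edge through each crossing. It is connected and has no loops. Let $X$ be its set of edges, oriented arbitrarily. Put $\epsilon(e)=+$ if the $0$-resolution at $e\in X$ joins the two black corners, and $\epsilon(e)=-$ if the $1$-resolution does.

From now on, $\Gamma$ is the group of integral $0$-chains of $G$ with coefficient sum zero, and $g$ is its rank. Let $A=C_\Gamma$, and let $\varphi_e\colon A\to C$ be evaluation at $\partial e\in\Gamma$. The \emph{Goeritz line bundle} of $D$ is
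\[
\cL:=\bigotimes_{e\in X}\varphi_e^*\,\cO(\epsilon(e)\,o).
\]

A line bundle $\mathcal M$ on an abelian variety determines a homomorphism $\psi_{\mathcal M}$ to the dual variety, which sends $a$ to $t_a^*\mathcal M\otimes\mathcal M^{-1}$ for $t_a$ the translation by $a$. It is additive in $\mathcal M$, and $\psi_{f^*\mathcal M}=\hat f\circ\psi_{\mathcal M}\circ f$ for every homomorphism $f$.

\begin{theorem}[\cite{Mum70}, \S16]
\label{thm:mumford}
Let $\mathcal M$ be a line bundle on an abelian variety over an algebraically closed field. If $\psi_{\mathcal M}$ has finite kernel, then exactly one cohomology group of $\mathcal M$ is nonzero, and $\chi(\mathcal M)^2=\deg\psi_{\mathcal M}$.
\end{theorem}

\begin{proof}[Proof of Proposition \ref{prop:limit}]
We may extend scalars to $\overline\F$. Choose a vertex $v_0$ of $G$. The differences $v-v_0$, for $v\neq v_0$, form a basis of $\Gamma$ and identify $A$ with $C^g$. Let $u_e\in\Z^g$ be the column of coordinates of $\partial e$. If we identify $C$ with its dual by $\psi_{\cO(o)}$, then $\psi_{\cL}$ is the endomorphism of $C^g$ with integer matrix
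\[
\sum_{e\in X}\epsilon(e)\,u_eu_e^{\mathsf T}.
\]
Up to an overall sign, this is a Goeritz matrix of $D$, so its determinant is $\pm\det(L)$ \cite[Chapter 9]{Lic97}. Multiplication by a nonzero integer $m$ on $C$ has degree $m^2$. Using the Smith normal form, we conclude that $\psi_\cL$ is an isogeny of degree $\det(L)^2$. Now apply Theorem \ref{thm:mumford}.
\end{proof}

\section{Spectral sequence from Khovanov homology to coherent cohomology}
\label{s:ss}

In this section we prove Proposition \ref{prop:page}, keeping the notation of Subsection \ref{ss:tait}. Each factor of $\cL$ is written as a mapping cone, and the tensor product of these cones is a cube. We compute its vertices first and its edges second. No signs appear, since the characteristic is two.

\subsection{A cube of complexes}

Define four complexes of vector bundles on $C$ by
\begin{align*}
\cP_+&=[\,\cO\to\cO(o)\,], & \cK_+&=[\,\cO\to\cO(o)\oplus\cO\,] &&\text{in degrees $-1$ and $0$},\\
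\cP_-&=[\,\cO(-o)\to\cO\,], & \cK_-&=[\,\cO(-o)\oplus\cO\to\cO\,] &&\text{in degrees $0$ and $1$}.
\end{align*}
Every component of a differential is the natural inclusion or the identity. The complexes $\cP_+$ and $\cP_-$ are equivariantly quasi-isomorphic to $\cO_o\otimes T$ and $\cO_o[-1]$, respectively. Cancelling the identity component gives a homotopy equivalence $\cK_\pm\simeq\cO(\pm o)$. There are termwise split exact sequences
\begin{equation}
\label{eq:cones}
0\to\cO\to\cK_+\to\cP_+\to0,\qquad 0\to\cP_-\to\cK_-\to\cO\to0.
\end{equation}
The complex in Proposition \ref{prop:page} is
\[
\cK:=\bigotimes_{e\in X}\varphi_e^*\cK_{\epsilon(e)}\simeq\cL.
\]

For $S\subset X$, let $S_\pm$ be the set of edges in $S$ of sign $\pm$, and put
\[
\cP_S:=\bigotimes_{e\in S}\varphi_e^*\cP_{\epsilon(e)}.
\]
Let $D_S$ be the resolution of $D$ which joins the black corners at precisely the crossings in $S$. Its number of one-resolutions is
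\begin{equation}
\label{eq:r}
r(S)=|S_-|+|X_+|-|S_+|.
\end{equation}
As a graded sheaf, $\cK=\bigoplus_S\cP_S$. By the choice of $\epsilon$, the quotient in each sequence \eqref{eq:cones} corresponds to the $0$-resolution and the subcomplex to the $1$-resolution. The differential of $\cK$ is thus the sum of the differentials of the $\cP_S$ and of one map for each edge of the cube of resolutions, and the latter maps raise $r$ by one. Filtering by $r$ gives a $\rho$-equivariant spectral sequence
\begin{equation}
\label{eq:ss}
E_1=\bigoplus_{S\subset X}\HH^*(A,\cP_S)\ \Longrightarrow\ H^*(A,\cL).
\end{equation}

\subsection{Vertices of the cube}

Let $\varphi_S\colon A\to C^S$ have components $\varphi_e$ for $e\in S$. Define
\[
M_S:=\HH^*(A,\mathbf L\varphi_S^*\cO_0).
\]
Up to a shift and a twist by a power of $T$, the external tensor product of the $\cP_{\epsilon(e)}$ is a locally free resolution of $\cO_0$ on $C^S$. Therefore
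\begin{equation}
\label{eq:shift}
\cP_S\simeq\mathbf L\varphi_S^*\cO_0\otimes T^{\otimes|S_+|}[-|S_-|],
\qquad
\HH^n(A,\cP_S)=M_S^{\,n-|S_-|}\otimes T^{\otimes|S_+|}.
\end{equation}
The algebra $H^*(A,\cO)$ acts on $M_S$ by cup product, and $\Ext^*_{C^S}(\cO_0,\cO_0)$ acts through the functor $\mathbf L\varphi_S^*$. The actions commute by naturality of the cup product. By \eqref{eq:exterior}, $M_S$ is a graded module over $\Lambda^*U_S$, where
\[
U_S:=(\Gamma\otimes\F)\oplus\F^S.
\]

Let $G_S$ be the subgraph of $G$ with all of its vertices and with edge set $S$. Write $b(S)$ for its first Betti number. We view $\F^S$ as the space of $1$-cochains on $G_S$. Taking homology and cohomology classes gives a surjection
\[
\pi_S\colon U_S\to W_S:=\widetilde H_0(G_S;\F)\oplus H^1(G_S;\F).
\]
Finally, let $B_S=C_{\widetilde H_0(G_S;\Z)}\subset A$. This is the kernel of $\varphi_S$.

\begin{lemma}
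\label{lem:vertex}
For every $S\subset X$, the following hold.
\begin{enumerate}[label=(\alph*)]
\item $\mathbf L\varphi_S^*\cO_0$ is quasi-isomorphic to a sum of $2^{b(S)}$ shifted copies of $\cO_{B_S}$.
\item $M_S\cong\Lambda^*W_S$ as a $\Lambda^*U_S$-module, with $\Lambda^iW_S$ in degree $i-b(S)$.
\item $M_S^{\,p}$ has weight $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
The boundary map $\Z^S\to\Gamma$ has kernel $H_1(G_S;\Z)$ and cokernel $\widetilde H_0(G_S;\Z)$, and both are free. If $N$ denotes its image, we can choose splittings
\[
\Z^S=N\oplus H_1(G_S;\Z),\qquad\Gamma=\widetilde H_0(G_S;\Z)\oplus N
\]
in which the boundary map is the identity on $N$. Put $I=C_N$ and $Q=C_{H_1(G_S;\Z)}$. We obtain equivariant decompositions
\[
A=B_S\times I,\qquad C^S=I\times Q,\qquad\varphi_S(z,z')=(z',0).
\]
Hence $\mathbf L\varphi_S^*\cO_0$ is the external tensor product of $\cO_{B_S}$, the skyscraper sheaf at the origin of $I$, and the derived fiber at the origin of the skyscraper sheaf on $Q$. The Koszul resolution identifies the last factor with $\Lambda^*(T_0^*Q)$, where $\Lambda^l$ lies in degree $-l$ and the differential is zero. Since $\dim Q=b(S)$, this proves (a).

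By the K\"unneth formula,
\[
M_S=H^*(B_S,\cO)\otimes H^0(I,\cO_0)\otimes\Lambda^*(T_0^*Q).
\]
In each factor the weight equals the degree, which proves (c).

The summands of $U_S=H^1(B_S,\cO)\oplus H^1(I,\cO)\oplus T_0I\oplus T_0Q$ act on the corresponding factors. The subspace $H^1(I,\cO)\oplus T_0I$ consists of the boundaries and the coboundaries, so it is $\ker\pi_S$. It acts with degree one on a one-dimensional factor, hence by zero. The first factor is free of rank one over $\Lambda^*H^1(B_S,\cO)$, with generator in degree $0$. The space $T_0Q$ acts on the last factor by contraction, so that factor is free of rank one over $\Lambda^*(T_0Q)$, with generator in degree $-b(S)$. This proves (b).
\end{proof}

Next we compare $W_S$ with the space $W(D_S)$ in the Khovanov complex. When $S\subset S'$, we include $U_S$ in $U_{S'}$ by extending cochains by zero.

\begin{lemma}
\label{lem:circles}
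There are isomorphisms $W_S\cong W(D_S)$ with the following property. If $S'=S\sqcup\{e\}$, then $U_S$ maps onto both $W(D_S)$ and $W(D_{S'})$, and the projection between these two spaces given by merging circles commutes with the two surjections.
\end{lemma}

\begin{proof}
The resolution $D_S$ is the boundary of a regular neighborhood of $G_S$. It cuts $S^2$ into black regions, which correspond to the components of $G_S$, and white regions, which correspond to the components of $S^2\setminus G_S$. Send each circle to the two regions it bounds. By the Mayer--Vietoris sequence, this gives an isomorphism
\[
W(D_S)\cong\widetilde H_0(G_S;\F)\oplus\widetilde H_0(S^2\setminus G_S;\F).
\]
Alexander duality identifies the second summand with $H^1(G_S;\F)$, naturally with respect to inclusions of subgraphs.

Suppose that $e$ joins two components of $G_S$. Then $D_{S'}$ is obtained from $D_S$ by a merge, and the set of white regions does not change. The projection $W_S\to W_{S'}$ is induced by inclusion on $\widetilde H_0$, and it is the inverse of the restriction isomorphism on $H^1$.

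Suppose instead that both ends of $e$ lie in one component. Then $D_S$ is obtained from $D_{S'}$ by a merge, and the set of black regions does not change. The projection $W_{S'}\to W_S$ is the identity on $\widetilde H_0$ and restriction on $H^1$.

In both cases the projection commutes with the maps from $U_S$. Since $e$ is not a loop, the coboundary of one of its ends expresses the class of $e$ in $H^1(G_{S'};\F)$ as a sum of classes of edges in $S$. Hence $U_S\to W_{S'}$ is onto.
\end{proof}

Lemmas \ref{lem:vertex} and \ref{lem:circles} identify the page $E_1$ in \eqref{eq:ss} with the vector space underlying the reduced Khovanov complex. The filtration degree is $r(S)=h+n_-$.

\begin{lemma}
\label{lem:gradings}
Up to additive constants depending only on the colored, oriented diagram, the total degree on $E_1$ is $-\delta$ and the weight is $-j$.
\end{lemma}

\begin{proof}
By \eqref{eq:shift} and Lemma \ref{lem:vertex}(b), $\Lambda^iW_S$ has total degree $n=i-b(S)+|S_-|$. The Euler characteristic of $G_S$ gives $\dim W_S=g-|S|+2b(S)$, and \eqref{eq:r} gives $|S|+r(S)=2|S_-|+|X_+|$. Substituting into \eqref{eq:gradings}, we find
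\[
\delta=\tfrac12\big(\dim W_S-2i-r(S)+n_+\big)=\tfrac12\big(g+n_+-|X_+|\big)-n.
\]
By \eqref{eq:shift} and Lemma \ref{lem:vertex}(c), the weight is
\[
n-|S_-|+|S_+|=n-r(S)+|X_+|.
\]
This differs by a constant from $-\delta-h=-j$.
\end{proof}

\subsection{Edges of the cube}

As in the computation of Ozsv\'ath and Szab\'o \cite[Section 6]{OS05}, the module structure leaves almost no freedom for the edge maps. Fix $S'=S\sqcup\{e\}$, and let $f$ be the component of $d_1$ between the summands indexed by $S$ and $S'$. Pull back the relevant sequence in \eqref{eq:cones} by $\varphi_e$ and tensor it with $\cP_S$. Then $f$ is the connecting map of the resulting short exact sequence, whose middle term is
\begin{equation}
\label{eq:middle}
\cP_S\otimes\varphi_e^*\cK_{\epsilon(e)}\simeq\cP_S\otimes\varphi_e^*\cO(\epsilon(e)\,o).
\end{equation}

\begin{lemma}
\label{lem:edge}
The map $f$ is $\Lambda^*U_S$-linear and nonzero.
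\end{lemma}

\begin{proof}
In the derived category of $A$, the connecting morphism has the form $\mathrm{id}_{\cP_S}\otimes u$. Thus $f$ commutes with cup products. An element $\xi\in\F^S$ acts on $\cP_S$ by a morphism of degree one, and its extension by zero acts on $\cP_{S'}=\cP_S\otimes\varphi_e^*\cP_{\epsilon(e)}$ by $\xi\otimes\mathrm{id}$. These morphisms commute with $\mathrm{id}\otimes u$, so $f$ is linear.

If $f$ were zero, the hypercohomology of \eqref{eq:middle} would have dimension $\dim M_S+\dim M_{S'}$. By Lemma \ref{lem:vertex}(a), its dimension is
\[
2^{b(S)}\dim H^*\big(B_S,\varphi_e^*\cO(\epsilon(e)\,o)\big).
\]
If both ends of $e$ lie in one component of $G_S$, then $\varphi_e$ is constant on $B_S$. The line bundle is trivial there, and the dimension is $\dim M_S$. Otherwise, $\partial e$ belongs to a basis of $\widetilde H_0(G_S;\Z)$, so $\varphi_e$ is a coordinate projection on $B_S$. Since $H^*(C,\cO(\pm o))$ is one-dimensional, the dimension is $\frac12\dim M_S$. In both cases it is smaller than $\dim M_S+\dim M_{S'}$, so $f\neq0$.
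\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:page}]
It remains to show that $f$ is the Khovanov edge map. By Lemmas \ref{lem:circles} and \ref{lem:edge}, both maps are $\Lambda^*U_S$-linear, and their common source is generated by $1$ as a $\Lambda^*U_S$-module. It is therefore enough to compare the images of $1$, and we know that $f(1)\neq0$. The map $f$ raises the filtration degree and the total degree by one, so it preserves $q$ by Lemma \ref{lem:gradings}.

For a merge, $f$ has the form $\Lambda^*W\to\Lambda^*(W/(v))$, where $v$ is the sum of the two merging circles. Preservation of $q$ puts $f(1)$ in $\Lambda^0=\F$. Hence $f(1)=1$.

For a split, $f$ has the form $\Lambda^*(W/(v))\to\Lambda^*W$, and preservation of $q$ puts $f(1)$ in $W$. Any lift of $v$ to $U_S$ annihilates the source, so $v\wedge f(1)=0$. Hence $f(1)=v$.
\end{proof}

As explained in Subsection \ref{ss:outline}, this completes the proof of Theorem \ref{thm:ss}.

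\section{Knots of width two}
\label{s:width}

We now compare Theorem \ref{thm:ss} with two older spectral sequences. Throughout this section $K$ is a knot, so $\det(K)$ is odd and Theorem \ref{thm:ss} applies.

\subsection{Pairings of generators}

\begin{lemma}
\label{lem:adjacent}
If $w(K)=2$, then the two occupied diagonals are adjacent.
\end{lemma}

\begin{proof}
Otherwise every differential in Theorem \ref{thm:ss} vanishes by (i). Then $E_\infty$ occupies two diagonals, contradicting (iii).
\end{proof}

We call these diagonals \emph{upper} and \emph{lower}, according to the value of $\delta$. We use the following results from the literature.

\begin{theorem}
\label{thm:known}
Let $K$ be a knot, and let $\Bbbk$ be $\F$ or $\Q$.
\begin{enumerate}[label=(\alph*)]
\item \textup{(\cite{BN05,Tur06}; see also \cite{KWZ19})} There is a spectral sequence from $\rKh(K;\Bbbk)$ to $\Bbbk$, the \emph{Bar-Natan spectral sequence}, whose differentials change $(\delta,j)$ by $(m-1,m)$ for $m\geq1$.
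\item \textup{(\cite{Ras15,Bal20})} There is a spectral sequence from $\rKh(K;\Q)$ to $\Q$, the \emph{$E(-1)$ spectral sequence}, whose differentials change $(\delta,j)$ by $(m-1,3m)$ for $m\ge1$.
\item \textup{(\cite{KM11})} If $\dim\rKh(K;\Bbbk)=1$, then $K$ is the unknot.
\item \textup{(\cite{LM86})} $V_K(e^{i\pi/3})=\pm(i\sqrt3)^d$, where $d=\dim H_1(\Sigma(K);\Z/3\Z)$.
\end{enumerate}
\end{theorem}

In the conventions of \cite{Bal20}, the differential $d_k$ in (b) raises $h$ by $k$ and lowers $q-3h$ by $3$. Since $q$ is even, only odd values $k=2m+1$ occur, which gives the stated degrees.

By a \emph{generator} we mean an element of a fixed bihomogeneous basis of $\rKh(K)$. Consider a spectral sequence which starts at a space with the same bigraded dimensions, has bihomogeneous differentials, and has a one-dimensional limit. Counting dimensions page by page divides the generators into one \emph{survivor} and a number of \emph{pairs}. Each pair has a source and a target, whose bidegrees differ by the bidegree of a nonzero differential. This division concerns bidegrees only, so we may use the same basis for different spectral sequences.

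When $w(K)=2$, the possible pairs are as follows, with generators labeled by their $j$-gradings.
\begin{enumerate}
\item[(S)] If $\det(K)=1$, Theorem \ref{thm:ss} pairs $j$ on the upper diagonal with $j+3m$ on the lower diagonal, for some $m\ge1$.
\item[(B)] The Bar-Natan spectral sequence pairs $j$ with $j+1$ on the same diagonal, or $j$ on the lower diagonal with $j+2$ on the upper diagonal.
\item[(E)] If $\rKh(K;\Q)$ and $\rKh(K)$ have the same bigraded dimensions, the $E(-1)$ spectral sequence pairs $j$ with $j+3$ on the same diagonal, or $j$ on the lower diagonal with $j+6$ on the upper diagonal.
\end{enumerate}

\subsection{The Jones polynomial}
\label{ss:jones}

\begin{proof}[Proof of Theorem \ref{thm:bound}]
Each generator contributes $(-1)^\delta z^j$ to $V_K(-z)$. If $w(K)=1$, it follows that $\dim\rKh(K)=\det(K)=1$, and the inequality holds. Assume that $w(K)=2$, and let $\delta_0$ be the upper diagonal.

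In the pairing (S), let the survivor have $j$-grading $j_0$, and let the pairs have $j$-gradings $j_l$ and $j_l+3m_l$ for $l\geq 1$. All sources lie on the upper diagonal, so
\begin{equation}
\label{eq:jones}
(-1)^{\delta_0}V_K(-z)=\pm z^{j_0}+\sum_{l\ge1}\big(z^{j_l}-z^{j_l+3m_l}\big).
\end{equation}
Set $z=-e^{i\pi/3}$, which is a primitive cube root of unity. The sum vanishes. Since $H_1(\Sigma(K);\Z)=0$, the left side is $\pm1$ by Theorem \ref{thm:known}(d). Hence $3\mid j_0$.

Let $\nu$ be the number of generators with $3\nmid j$. The survivor is not among them, and the two members of a pair have the same $j$-grading modulo $3$. These generators therefore form exactly $\nu/2$ pairs. Apply to \eqref{eq:jones} the linear functional which sends $z^j$ to $j$ if $3\nmid j$, and to $0$ otherwise. We obtain
\begin{equation}
\label{eq:moment}
|\mu(K)|=\sum_{l\geq1,\ 3\nmid j_l}3m_l\ \ge\ \tfrac32\,\nu.
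\end{equation}

Now use the pairing (B) over $\F$. The $j$-gradings in a pair differ by $1$ or $2$, so every pair contains a generator with $3\nmid j$. There are thus at most $\nu$ pairs. Together with \eqref{eq:moment}, this gives
\[
\dim\rKh(K)\le1+2\nu\le1+\tfrac43\,|\mu(K)|.
\]

If $\mu(K)=0$, then $K$ is the unknot by Theorem \ref{thm:known}(c). Finally, if $V_K(t)=V_K(t^{-1})$, then the terms indexed by $j$ and $-j$ in the definition of $\mu(K)$ cancel, so $\mu(K)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $V_K(t)=1$, then $\det(K)=1$ and $\mu(K)=0$. Apply Theorem \ref{thm:bound}.
\end{proof}

\begin{remark}
The argument needs part (ii) of Theorem \ref{thm:ss}. Consider the bigraded space with one generator for each of $j=0,\dots,6$ on the diagonal $\delta=0$, and one for each of $j=1,\dots,6$ on the diagonal $\delta=-1$. Its graded Euler characteristic is $1$, and it admits pairings of types (B) and (E). It is also compatible with (i) and (iii), since a differential $d_2$ could pair $j$ on the upper diagonal with $j+1$ on the lower one.
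\end{remark}

\subsection{Torsion}

We need two further facts. First, unreduced homology over $\F$ satisfies $\dim\Kh(K;\F)=2\dim\rKh(K)$ \cite{Shu14}. Second, if $\Kh(K;\Z)$ has no element of order two, then the reduced Bar-Natan homology of $K$ over $\Q[H]$ has no summand $\Q[H]/(H)$; see \cite[Proposition 9.3]{KWZ19} and \cite[proof of Theorem 1]{GW23}. In other words, the differential with $m=1$ in Theorem \ref{thm:known}(a) then vanishes over $\Q$.

\begin{proof}[Proof of Theorem \ref{thm:torsion}]
Suppose that $\Kh(K;\Z)$ has no element of order two. The universal coefficient theorem and the exact sequence relating reduced and unreduced homology give
\[
2\dim\rKh(K)=\dim\Kh(K;\F)=\dim\Kh(K;\Q)\le2\dim\rKh(K;\Q).
\]
In each bidegree, the dimension of $\rKh(K;\Q)$ is at most that of $\rKh(K)$. Hence the two have the same bigraded dimensions.

Since $K$ is nontrivial, the rational Bar-Natan spectral sequence has at least one pair. None of its pairs lies within a diagonal. Thus $w(K)=2$, and each pair joins $j$ on the lower diagonal to $j+2$ on the upper diagonal. Taking the mirror image preserves our hypotheses and exchanges the upper and lower diagonals. We may therefore assume that the upper diagonal is the larger one, so that it contains the survivor. The $j$-gradings of the generators are then
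\[
b_1\le\dots\le b_p\quad\text{(lower)},\qquad a,\ b_1+2,\ \dots,\ b_p+2\quad\text{(upper)}
\]
for some $p\ge1$. Denote the survivor, of grading $a$, by $\alpha$. In particular $\det(K)=1$, so the pairing (S) is available.

By counting, the survivor of (S) is also on the upper diagonal. Each lower generator is therefore paired in (S) with its own upper generator, whose grading is smaller by at least $3$. For $1\le l<p$, the first $l+1$ lower generators yield $l+1$ distinct upper generators of grading at most $b_{l+1}-3$. At least $l$ of these differ from $\alpha$, so $b_l+2\le b_{l+1}-3$. That is,
\begin{equation}
\label{eq:sparse}
b_{l+1}-b_l\geq5\qquad\text{for }1\le l<p.
\end{equation}

Now consider the pairing (E), which has $p$ pairs. A pair not containing $\alpha$ would force two of the $b_l$ to differ by $3$ or by $4$, contrary to \eqref{eq:sparse}. Hence every pair contains $\alpha$, and $p=1$. The single pair in (E) gives $a\in\{b_1-1,\ b_1+5,\ b_1+6\}$. On the other hand, the source of the single pair in (S) has grading at most $b_1-3$. It must be $\alpha$, so $a\le b_1-3$. This is a contradiction.
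\end{proof}

\end{document}
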